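\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{TheoremX}{Theorem}
\renewcommand{\theTheoremX}{\Alph{TheoremX}}
\newtheorem{CorollaryX}{Corollary}
\renewcommand{\theCorollaryX}{\Alph{CorollaryX}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\epsilon}
\newcommand{\tQ}{\tilde Q}
\newcommand{\htop}{\operatorname{h_{\scriptscriptstyle top}}}
\newcommand{\vol}{\operatorname{vol}}
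\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Hh}{\operatorname{H}}

\begin{document}

\title[Entropy of Integrable Systems]{Entropy and Barcode Growth of
  Real Analytic Integrable Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We prove that a real analytic completely integrable system has zero
  topological entropy, in every dimension and with no condition on its
  singularities. For smooth integrals this is false, by an example of
  Bolsinov and Taimanov. The theorem is local near a compact invariant
  set, allows meromorphic integrals, and does not require the system
  to be Hamiltonian. For an analytic Liouville integrable Hamiltonian
  diffeomorphism of a closed monotone $2n$-manifold, we show that the
  Floer barcode of the $k$-th iterate has $O(k^n)$ bars. As an
  application, a closed $n$-manifold with an analytically integrable
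  geodesic flow has a rationally elliptic universal covering, and its
  Betti numbers do not exceed those of the $n$-torus.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper concerns the complexity of completely integrable systems,
as measured by topological entropy and by the growth of the Floer
barcode. We show that both kinds of complexity are polynomial when the
system and its integrals are real analytic, however degenerate the
singularities may be.

There are three main results. An analytic system has zero topological
entropy on every compact invariant set near which it is integrable by
analytic or meromorphic integrals (Theorem \ref{thm:A} and Corollary
\ref{cor:A}). For an analytic Liouville integrable map of a closed
$2n$-manifold, the volume of the graph of the $k$-th iterate is
$O(k^n)$, and so is the total number of bars in its Floer barcode
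(Theorem \ref{thm:B}). Finally, a closed manifold with an analytically
integrable geodesic flow is subject to strong topological
restrictions: its universal covering is rationally elliptic, and its
Betti numbers are bounded by those of the torus of the same dimension
(Theorem \ref{thm:C}).

Liouville tori carry no entropy, so the whole difficulty lies in the
singular set of the integrals. Paternain proved that the entropy
vanishes under various assumptions on this set and proposed this as a
route to topological obstructions to integrability;
\cite{Pa91,Pa92,Pa94}. Some assumption is needed. Building on a
construction of Butler, \cite{Bu}, Bolsinov and Taimanov found an
analytic geodesic flow which has positive entropy and is integrable by
$C^\infty$ integrals; \cite{BT}. Whether this can happen with analytic
integrals was left open. To our knowledge, the answer has been known
only for two degrees of freedom or under additional hypotheses on the
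singularities; see Remark \ref{rmk:history}.

The parallel question in Floer theory goes back to the work of \c
Cineli, Ginzburg and G\"urel, \cite{CGG}. They introduced barcode
entropy, the exponential growth rate of the number of bars longer than
$\eps$, and bounded it from above by the volume growth of the graph
and by topological entropy. They also observed that for an analytic
autonomous Hamiltonian on a surface the number of bars grows
polynomially. Barut and Ginzburg, \cite{BG}, obtained a bound of
degree $n$ for analytic or convex toric systems, where the
singularities are as simple as possible. Theorem \ref{thm:B} gives the
same degree for all analytic integrable systems.

Our method avoids any analysis of the singular set. Entropy, volume
and the number of bars can all be computed from long pieces of regular
orbits, provided that the estimates are uniform up to the singular
set. The uniformity comes from tame geometry. The natural time
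coordinates along the regular fibers are integrals of subanalytic
forms. They blow up at the singular set, but they are definable in an
o-minimal structure. In these coordinates the map is a piecewise
translation with finitely many translation vectors on each fiber.
Since translations commute, the graph of the $k$-th iterate is covered
by polynomially many pieces from a single definable family.

Section \ref{sec:results} contains the definitions, the statements and
a discussion of earlier work. The facts we need from tame geometry and
Floer theory are collected in Section \ref{sec:prelim}. The main
construction is carried out in Section \ref{sec:translations}.
Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are derived from it
in Sections \ref{sec:pf-A}, \ref{sec:pf-B} and \ref{sec:pf-C},
respectively.

\section{Key definitions and results}
\label{sec:results}

\subsection{Definitions}
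\label{sec:def}
In what follows, \emph{analytic} means real analytic. A function or a
vector field is \emph{meromorphic} if it is locally the quotient of an
analytic one by an analytic function with nowhere dense zero set.

Let $M$ be an analytic manifold of dimension $d$ and let $K\subset M$
be compact. Let $\varphi$ be an analytic diffeomorphism from a
neighborhood of $K$ onto an open subset of $M$ such that
$\varphi(K)=K$. We use the broad notion of integrability due to
Bogoyavlenskij, \cite{Bo}.

\begin{Definition}[Integrability]
  \label{def:int}
  The map $\varphi$ is \emph{integrable near $K$} if on some
  neighborhood of $K$ there are meromorphic vector fields
  $X_1,\ldots,X_p$ and meromorphic functions $f_1,\ldots,f_q$, where
  $p+q=d$, such that
  \begin{itemize}
  \item[(i)] $X_1\wedge\ldots\wedge X_p\neq 0$ and
    $df_1\wedge\ldots\wedge df_q\neq 0$ on a dense set;
  \item[(ii)] $[X_i,X_j]=0$ and $X_if_j=0$;
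  \item[(iii)] $\varphi_*X_i=X_i$ and $f_j\circ\varphi=f_j$.
  \end{itemize}
  The identities are required wherever both sides are defined. An
  analytic flow is integrable near $K$ if its time-one map is.
\end{Definition}

The vector fields need not be complete, the level sets need not be
compact, and $K$ may lie entirely in the set where the data are
dependent or have poles. The main example is the classical one.

\begin{Definition}[Liouville integrability]
  \label{def:Liouville}
  An analytic symplectomorphism $\varphi$ of an analytic symplectic
  manifold $(M^{2n},\omega)$ is \emph{Liouville integrable} if it
  preserves $n$ analytic functions $f_1,\ldots,f_n$ which Poisson
  commute and are independent on a dense set.
\end{Definition}

Such a map satisfies Definition \ref{def:int} with $p=q=n$ and $X_i$
the Hamiltonian vector field of $f_i$. The same is true when the
functions $f_i$ are only meromorphic.

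Fix a metric on $M$. We denote by $\sep_\eps(k)$ the largest
cardinality of a set $E\subset K$ such that for any two distinct
points $x,y\in E$ the distance between $\varphi^j(x)$ and
$\varphi^j(y)$ is greater than $\eps$ for some $0\leq j\leq k$. Thus
$$
\htop(\varphi|_K)=\lim_{\eps\searrow 0}\limsup_{k\to\infty}
\frac{\log \sep_\eps(k)}{k}.
$$
When $M$ is closed, $\Gamma_k\subset M\times M$ stands for the graph
of $\varphi^k$. For a Hamiltonian diffeomorphism $\varphi$ of a closed
monotone symplectic manifold, $b_\eps(\varphi)$ is the number of bars
of length greater than $\eps$ in its Floer barcode, taken over all
free homotopy classes of loops; see Section \ref{sec:barcodes}.

\subsection{Main results}
\label{sec:main}

\begin{TheoremX}
  \label{thm:A}
  Assume that $\varphi$ is integrable near $K$. Then
  $$
  \htop(\varphi|_K)=0.
  $$
  Moreover, there is a constant $D$ such that for every $\eps>0$ we
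  have $\sep_\eps(k)\leq C_\eps k^D$ for some $C_\eps$ and all
  $k\geq 1$.
\end{TheoremX}

In other words, the polynomial entropy of $\varphi|_K$, in the sense
of \cite{Ma}, is finite. Applying the theorem to the time-one map of a
Hamiltonian flow, we obtain the following.

\begin{CorollaryX}
  \label{cor:A}
  Let $H$ be an analytic Hamiltonian on an analytic symplectic
  manifold of dimension $2n$. Assume that $H$ has $n$ Poisson
  commuting analytic or meromorphic first integrals which are
  independent on a dense set. Then the flow of $H$ has zero
  topological entropy on every compact invariant set. In particular,
  an analytically integrable geodesic flow on a closed manifold has
  zero topological entropy.
\end{CorollaryX}

For volumes and barcodes we can specify the degree of growth.

\begin{TheoremX}
  \label{thm:B}
  Let $\varphi$ be a Liouville integrable symplectomorphism of a
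  closed analytic symplectic manifold $M^{2n}$. Then there is a
  constant $C$ such that
  $$
  \vol(\Gamma_k)\leq Ck^n \quad\textrm{for all } k\geq 1.
  $$
  If in addition $M$ is monotone and $\varphi$ is Hamiltonian, then
  $$
  b_\eps\big(\varphi^k\big)\leq Ck^n \quad\textrm{for all } k\geq 1
  \textrm{ and all } \eps>0.
  $$
  For an analytic symplectomorphism which is only integrable on $M$ in
  the sense of Definition \ref{def:int}, both bounds hold with $n$
  replaced by some finite exponent.
\end{TheoremX}

Here $C$ depends neither on $\eps$ nor on the ground field, so the
theorem bounds the number of all bars, however short. The exponent in
the volume bound cannot be lowered. Indeed, in action-angle
coordinates $\varphi^k(I,\vartheta)=(I,\vartheta+k\nabla h(I))$, and
the projection of $\Gamma_k$ to the two sets of angles has Jacobian
$\pm k^n\det h''$. Hence $\vol(\Gamma_k)\geq \mathit{const}\cdot k^n$
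once the twist is non-degenerate somewhere.

Recall that a simply connected space $Y$ is \emph{rationally elliptic}
if both $\Hh_*(Y;\Q)$ and $\pi_*(Y)\otimes\Q$ have finite total
dimension.

\begin{TheoremX}
  \label{thm:C}
  Let $Q$ be a closed connected analytic Riemannian manifold of
  dimension $n$ whose geodesic flow is integrable near the unit sphere
  bundle in $T^*Q$. Then
  \begin{itemize}
  \item[\rm (i)] $\pi_1(Q)$ is virtually nilpotent and the universal
    covering $\tQ$ is rationally elliptic;
  \item[\rm (ii)] $\dim\Hh_i(Q;\Q)\leq\binom{n}{i}$ for all $i$;
  \item[\rm (iii)] if $Q$ is simply connected, then for every field
    $\F$ the Betti numbers $\dim \Hh_i(\Omega Q;\F)$ of the based loop
    space grow at most polynomially.
  \end{itemize}
\end{TheoremX}

For instance, a simply connected 4-manifold with an analytically
integrable geodesic flow is homeomorphic to $S^4$, $\CP^2$,
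$S^2\times S^2$, $\CP^2\#\CP^2$ or $\CP^2\#\overline{\CP}{}^2$, for
these are the only rationally elliptic ones; see \cite[Chap.\
5]{Pa99}. Commuting integrals given only on the unit sphere bundle are
covered by the theorem, as they can be extended by homogeneity.

\subsection{Discussion and further remarks}
\label{sec:discussion}

\begin{Example}[The role of the hypotheses]
  \label{ex:sharp}
  Let $A$ be a hyperbolic automorphism of $\T^2$ with eigenvalues
  $\lambda^{\pm 1}$, $\lambda>1$, and eigenvectors $e_\pm$. The map
  $\varphi(x,v)=(Ax,\lambda v)$ of $\T^2\times\R$ has entropy
  $\log\lambda$ on $K=\T^2\times\{0\}$. It preserves the meromorphic
  frame
  $$
  ve_+,\quad v^{-1}e_-,\quad v\partial_v,
  $$
  which spans a solvable Lie algebra. Thus commutativity in Definition
  \ref{def:int} cannot be weakened to solvability. Furthermore,
  $\varphi$ preserves the function $\sin(2\pi\log|v|/\log\lambda)$.
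  Together with the first two vector fields, this function satisfies
  (i)--(iii) on the complement of $K$. Thus it is not enough for the
  data to be analytic on an open dense set. This is the mechanism
  behind the example in \cite{BT}.
\end{Example}

\begin{Remark}[Earlier work on entropy and topology]
  \label{rmk:history}
  Kozlov showed that a surface of genus greater than one carries no
  analytically integrable geodesic flow; \cite{Ko79}. Taimanov
  extended this to all dimensions, proving that for an analytic
  Liouville integrable geodesic flow $\pi_1(Q)$ is virtually abelian
  and $\dim\Hh_1(Q;\Q)\leq n$; \cite{Ta}. Under his hypotheses this is
  stronger than the first half of Theorem \ref{thm:C}(i). His proof
  already relies on subanalytic geometry, applied to the fibration by
  Liouville tori, and it is the closest predecessor of ours. The bound
  in Theorem \ref{thm:C}(ii) is a conjecture going back to Kozlov and
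  Taimanov; see \cite{Ko96,Pav}.

  Paternain proved the vanishing of entropy for two degrees of freedom
  under conditions which include analyticity, \cite{Pa91}, and in
  higher dimensions for periodic or non-degenerate integrals,
  \cite{Pa92,Pa94}. The passage from zero entropy to rational
  ellipticity of a simply connected manifold is due to Gromov and
  Paternain; see \cite{Pa99}. Paternain and Petean studied the case of
  an infinite fundamental group, \cite{PP}, and Section \ref{sec:pf-C}
  follows the same line of thought.
\end{Remark}

\begin{Remark}[Sources of the method]
  The definability of parametric integrals, which we use as a black
  box, is due to Lion, Rolin and Comte and to Cluckers and Miller;
  \cite{LR,CLR,CM}. The idea of exploiting o-minimality of flat
  coordinates on a degenerating family of tori is familiar from
  Diophantine geometry; see \cite{PZ,PS}. A single piecewise isometry
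  with polyhedral pieces has zero entropy, \cite{Buz}, and Section
  \ref{sec:pf-A} can be viewed as a version of this fact for
  translations, uniform over a non-compact family. The perturbations
  in Section \ref{sec:pf-B} are an analytic form of the Lagrangian
  tomographs from \cite{CGG}.
\end{Remark}

\begin{Remark}[Non-integrability]
  By Theorem \ref{thm:A}, a horseshoe rules out meromorphic
  integrability in every neighborhood of it. This remains so when the
  horseshoe lies in an invariant submanifold of high codimension, with
  arbitrary dynamics in the normal directions. For two degrees of
  freedom, results of this kind are classical; \cite{Mo}. In a similar
  vein, no analytic Reeb flow is integrable on a contact manifold
  where all Reeb flows have positive entropy; see \cite{AM,MS} for
  examples.
\end{Remark}

\begin{Remark}[Limitations]
  Theorem \ref{thm:A} is not a formal consequence of a bound on the
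  barcode, because barcode entropy can be smaller than topological
  entropy; \cite{Ci}. Our exponent $D$ is surely far from optimal. We
  also use the analyticity of $\varphi$ itself, and we do not know if
  Theorems \ref{thm:A} and \ref{thm:B} hold for a merely smooth
  symplectomorphism which preserves $n$ commuting analytic functions.
\end{Remark}

\section{Preliminaries}
\label{sec:prelim}

\subsection{Conventions and notation}
\label{sec:conv}
We fix a proper analytic embedding $M\subset\R^N$, which exists by
\cite{Gra}. Distances and volumes are Euclidean, and vector fields are
treated as maps to $\R^N$. The letter $C$ denotes constants
independent of the order of iteration $k$; its value may change from
line to line.

A subset of a Euclidean space is called \emph{subanalytic} if it is
globally subanalytic, i.e., definable in the structure
$\R_{\mathrm{an}}$. For bounded sets this is the usual notion. The
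word \emph{definable} always refers to the larger structure
$\R_{\mathrm{an},\exp}$, obtained by adding the exponential function.
A map is subanalytic or definable if its graph is. For instance, the
restriction of an analytic map to a relatively compact subanalytic
subset of its domain is subanalytic. Each of the two classes is closed
under all constructions given by first-order formulas. A
\emph{definable family} $\{S_\xi\}$ is the collection of slices of one
definable set. A finite union of definable families is again such a
family.

\subsection{Tame geometry}
\label{sec:tame}
Both structures are o-minimal; \cite{DM,DMM}. Hence the following
facts hold in each of them. For (T1)--(T3) see \cite[Chaps.\ 3, 4, 6,
8, 9]{vdD}, for (T4) see \cite[Chap.\ 5]{YC}, and for (T5) see
\cite{ADHMS,Ba}.

\begin{itemize}
\item[(T1)] \emph{Finiteness.} A definable set has finitely many
  connected components, and their number is uniformly bounded in a
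  definable family. The components are definable, and any two points
  of a component are joined in it by a continuous definable path. A
  discrete or countable definable set is finite. A definable function
  of one variable is piecewise $C^1$ and piecewise monotone.

\item[(T2)] \emph{Dimension.} Let $g\colon S\to Y$ be a definable map
  to a definable manifold. If all fibers have dimension at most $e$,
  then $\dim S\leq e+\dim Y$. If $\dim S\leq\dim Y$, then almost all
  fibers are finite. A nowhere dense definable subset of $Y$ has
  measure zero.

\item[(T3)] \emph{Triviality.} Let $g\colon S\to\R^q$ be continuous
  and definable. Then $g(S)$ can be partitioned into finitely many
  definable sets $B$, for each of which there is a definable
  homeomorphism $\Phi\colon B\times Y\to g^{-1}(B)$ with
  $g(\Phi(c,y))=c$. Here $Y$ is a finite union of disjoint open
  simplices in a Euclidean space.

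\item[(T4)] \emph{Volume.} If the members of a definable family lie in
  a fixed ball and have dimension at most $d$, then their
  $d$-dimensional Hausdorff measures are uniformly bounded.

\item[(T5)] \emph{Counting.} For every definable family of subsets of
  $\R^d$ there is a constant $C$ such that any $J\geq 1$ members
  divide $\R^d$ into at most $CJ^d$ classes. Here two points are in
  the same class if they belong to exactly the same sets among these
  $J$ members.
\end{itemize}

By (T1), the finite members of a definable family have uniformly
bounded cardinality. Listing their points in lexicographic order, we
obtain finitely many definable functions of the parameter. We will use
this observation repeatedly.

The structure $\R_{\mathrm{an},\exp}$ enters through the next result;
see \cite{LR,CLR} and \cite[Thm.\ 1.3]{CM}.

\begin{Theorem}[Parametric integrals]
  \label{thm:integral}
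  Let $g\colon S\times[0,1]\to\R$ be subanalytic, and assume that
  $g(x,\cdot)$ is integrable for every $x\in S$. Then the function
  $x\mapsto\int_0^1g(x,t)\,dt$ is a finite sum of finite products of
  subanalytic functions and logarithms of positive subanalytic
  functions. In particular, it is definable.
\end{Theorem}

\subsection{Barcodes}
\label{sec:barcodes}
We need only two facts from \cite[Sects.\ 3.3 and 4.1]{CGG}. Let $M$
be closed and monotone. For a non-degenerate Hamiltonian
diffeomorphism $\psi$, the Floer complex is generated by the fixed
points, and hence $b_\eps(\psi)\leq|\Fix(\psi)|$. For an arbitrary
$\varphi$, the number $b_\eps(\varphi)$ is by definition the lower
limit of $b_\eps(\psi)$ as a non-degenerate $\psi$ tends to $\varphi$.
Therefore, for any sequence of non-degenerate Hamiltonian
diffeomorphisms $\psi_i$ converging to $\varphi$ in the
$C^\infty$-topology and every $\eps>0$,
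\begin{equation}
  \label{eq:bars}
  b_\eps(\varphi)\leq\liminf_{i\to\infty}|\Fix(\psi_i)|.
\end{equation}

\section{Integrable maps as piecewise translations}
\label{sec:translations}
Throughout this section, $\varphi$ is integrable near $K$.

\subsection{The regular set}
\label{sec:regular}
Let $V$ be an open subanalytic neighborhood of $K$ whose closure is
compact and lies in the domain of $\varphi$ and of the data from
Definition \ref{def:int}. Fix an open dense subanalytic set
$W\subset V$ on which the fields $X_i$ and the functions $f_j$ are
analytic and subanalytic, and the inequalities in Definition
\ref{def:int}(i) hold everywhere.

Such a set exists. Cover the closure of $V$ by finitely many closed
coordinate balls, near each of which the data are written as
quotients. Remove from $V$ the zero sets of the denominators in these
balls, and then the points where the fields or the differentials are
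dependent. The removed set is subanalytic, closed in $V$ and nowhere
dense.

Set
$$
W_k=\{x\mid \varphi^j(x)\in W\textrm{ for all } 0\leq j\leq k\},
$$
and define $V_k$ in the same way. Then $V_k$ is an open neighborhood
of $K$. Since $\varphi$ is a diffeomorphism onto its image,
$V_k\setminus W_k$ has measure zero by (T2). In particular, $W_k$ is
dense in $V_k$.

The map $F=(f_1,\ldots,f_q)\colon W\to\R^q$ is a submersion. We call
the connected components of its fibers \emph{leaves}. The fields $X_i$
form a commuting frame on each leaf. Hence the $\R^p$-valued one-form
$\theta$ on the leaves, defined by
$$
\theta\Big(\sum a_iX_i\Big)=(a_1,\ldots,a_p),
$$
is closed. Its local primitives are coordinate systems on the leaves,
which we call \emph{flat charts}. On $W_1$ the map $\varphi$ preserves
$F$ and $\theta$, so it is locally a translation in flat charts.

\subsection{Definable flat coordinates}
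\label{sec:flat}
The first step is to cover all leaves at once by finitely many pieces
of flat charts.

\begin{Lemma}
  \label{lemma:flat}
  There exist a subanalytic map $o\colon W\to W$, a definable map
  $\tau\colon W\to\R^p$ and a finite partition $\mathcal P$ of $W$
  into subanalytic sets with the following properties.
  \begin{itemize}
  \item[\rm (i)] The map $o$ sends every leaf to a single point of
    that leaf.
  \item[\rm (ii)] For every $x\in W$, the vector $\tau(x)$ is the
    integral of $\theta$ over a path from $o(x)$ to $x$ in the leaf
    through $x$.
  \item[\rm (iii)] For every $P\in\mathcal P$ and $c\in\R^q$, the
    restriction of $\tau$ to $P\cap F^{-1}(c)$ agrees near each point
    with the restriction of a flat chart.
  \end{itemize}
\end{Lemma}

\begin{proof}
  Apply (T3) to $F$ in the subanalytic category. It suffices to work
  over one of the resulting sets $B$. Let
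  $\Phi\colon B\times Y\to F^{-1}(B)$ be the trivialization. Choose a
  base point in each component of $Y$. For each open simplex $\sigma$
  of $Y$, choose a continuous subanalytic path in $Y$ from the base
  point of its component to the barycenter of $\sigma$. For
  $y\in\sigma$, let $\beta_y\colon[0,1]\to Y$ be this path followed by
  the straight segment from the barycenter to $y$.

  For $x=\Phi(c,y)$, set
  $$
  \gamma_x(t)=\Phi\big(c,\beta_y(t)\big),\qquad
  o(x)=\gamma_x(0),\qquad \tau(x)=\int_{\gamma_x}\theta.
  $$
  The elements of $\mathcal P$ are the sets $\Phi(B\times\sigma)$. The
  map $(x,t)\mapsto\gamma_x(t)$ is subanalytic and continuous in $t$.
  Assertions (i) and (ii) hold because $\Phi(c,\cdot)$ is a
  homeomorphism of $Y$ onto $F^{-1}(c)$.

  By (T1), each path $\gamma_x$ is piecewise $C^1$ with piecewise
  monotone coordinates, and hence absolutely continuous. Its image is
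  a compact subset of a leaf, on which $\theta$ is bounded. Thus the
  function $g(x,t)=\theta\big(\dot\gamma_x(t)\big)$, extended by zero
  where the derivative does not exist, is integrable in $t$ for every
  $x$. It is subanalytic, since the fields $X_i$ are. By Theorem
  \ref{thm:integral}, $\tau$ is definable.

  To prove (iii), fix $c$ and $\sigma$, and let $T$ be the leaf
  containing $\Phi(\{c\}\times\sigma)$. On the universal covering of
  $T$ the form $\theta$ has a primitive $\tilde\tau$ vanishing at a
  lift of the base point. The paths $\gamma_x$ depend continuously on
  $y\in\sigma$. Lifting them and taking end-points, we obtain a
  continuous section of the covering over $\Phi(\{c\}\times\sigma)$,
  and $\tau$ is the composition of this section with $\tilde\tau$.
  Locally, such a composition is the restriction of a flat chart.
\end{proof}

Set
$$
\Psi=(F,\tau)\colon W\to\R^q\times\R^p=\R^d.
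$$

\begin{Lemma}
  \label{lemma:injective}
  The fibers of $\Psi$ are finite, and there is a finite partition of
  $W$ into definable sets $R_b$ on each of which $\Psi$ is injective.
\end{Lemma}

\begin{proof}
  By Lemma \ref{lemma:flat}(iii), a fiber of $\Psi$ meets each
  $P\in\mathcal P$ in a discrete set. By (T1), the fibers are finite
  and have bounded cardinality. Let $R_b$ consist of the points which
  occupy the $b$-th place in their fiber in lexicographic order.
\end{proof}

\subsection{Translation vectors}
\label{sec:vectors}
Next we show that, in the coordinates $\Psi$, the map $\varphi$ is a
piecewise translation.

\begin{Lemma}
  \label{lemma:vectors}
  There exist definable maps $v_1,\ldots,v_r\colon\R^q\to\R^p$, where
  $r\geq 1$, such that for every $x\in W_1$,
  $$
  \tau(\varphi(x))-\tau(x)\in\big\{v_1(F(x)),\ldots,v_r(F(x))\big\}.
  $$
\end{Lemma}

\begin{proof}
  Fix $c\in\R^q$ and $P,P'\in\mathcal P$. Near each point of the set
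  $$
  F^{-1}(c)\cap P\cap\varphi^{-1}(P'),
  $$
  we have $\tau\circ\varphi-\tau=\chi'\circ\varphi-\chi$ for some flat
  charts $\chi$ and $\chi'$, by Lemma \ref{lemma:flat}(iii). The
  right-hand side is locally constant on the leaf, because $\varphi$
  preserves $\theta$. The set in question is definable and hence has
  finitely many components. It follows that $\tau\circ\varphi-\tau$
  takes finitely many values on $W_1\cap F^{-1}(c)$. These finite sets
  of values form a definable family parametrized by $c$. List them in
  lexicographic order and complete the lists by zeros.
\end{proof}

As a consequence, for $x\in W_k$ and $c=F(x)$,
\begin{equation}
  \label{eq:sum}
  \Psi\big(\varphi^k(x)\big)=\Big(c,\ \tau(x)+\sum_{i=1}^r m_iv_i(c)\Big)
\end{equation}
for some integers $m_i\geq 0$ with $\sum m_i=k$. There are $r^k$ ways
to choose a sequence of $k$ translations, but at most $(k+1)^r$
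possible vectors $m$. All polynomial bounds in this paper come from
this observation.

When the leaves are compact, the number of independent translations
can be controlled.

\begin{Lemma}
  \label{lemma:compact}
  Assume that $\varphi(W)=W$ and that all leaves are compact. Then
  there exist positive integers $s$ and $A$ and definable maps
  $w_0,\ldots,w_p\colon W\to\R^p$, constant on the leaves, such that
  $\varphi^s$ preserves every leaf and, for every $x\in W$,
  $$
  \tau(\varphi^s(x))-\tau(x)=w_0(x)+\sum_{j=1}^p m_jw_j(x)
  $$
  for some integers $m_j$ with $|m_j|\leq A$.
\end{Lemma}

\begin{proof}
  By (T1), every fiber of $F$ consists of at most $e$ leaves for some
  $e$. These leaves are permuted by $\varphi$, so $\psi=\varphi^s$
  with $s=e!$ preserves each of them. The proof of Lemma
  \ref{lemma:vectors} applies to $\psi$. Thus $\tau\circ\psi-\tau$
  takes a bounded number of values on each leaf. The leaf through $x$
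  is the set $\{y\mid o(y)=o(x)\}$. Hence, listing these values and
  repeating the last one if necessary, we obtain definable maps
  $u_0,\ldots,u_l\colon W\to\R^p$ which are constant on the leaves.

  Let $T$ be a leaf and $o_T$ its base point. Since $T$ is compact,
  the fields $X_i$ generate a transitive action of $\R^p$ on $T$ whose
  stabilizer is a lattice $\Lambda_T$. By Lemma \ref{lemma:flat}(ii),
  $x=\tau(x)\cdot o_T$ for all $x\in T$. The map $\psi$ commutes with
  the action, and therefore
  $$
  \psi(x)=\tau(x)\cdot\psi(o_T)=\big(\tau(x)+\tau(\psi(o_T))\big)\cdot o_T.
  $$
  We conclude that all values of $\tau\circ\psi-\tau$ on $T$ are
  congruent modulo $\Lambda_T$. In other words,
  $u_i(x)-u_0(x)\in\Lambda_T$ for all $i$.

  Going through the vectors $u_i(x)-u_0(x)$ in order, discard those
  which are real linear combinations of the preceding ones. At most
  $p$ vectors remain. Denote them by $z_1(x),z_2(x),\ldots$ and
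  complete this list by zeros to length $p$. Then
  $$
  u_i(x)-u_0(x)=\sum_{j=1}^p a_{ij}(x)z_j(x),
  $$
  with uniquely determined coefficients if we set $a_{ij}(x)=0$
  whenever $z_j(x)=0$. The maps $z_j$ and the functions $a_{ij}$ are
  definable and constant on the leaves. All vectors involved belong to
  one lattice, so the numbers $a_{ij}(x)$ are rational. By (T1), a
  definable function with rational values takes only finitely many
  values. Let $\Delta$ be their common denominator, and set $w_0=u_0$,
  $w_j=z_j/\Delta$ and $A=1+\Delta\max|a_{ij}|$.
\end{proof}

\section{From piecewise translations to entropy}
\label{sec:pf-A}
In this section we prove Theorem \ref{thm:A} by counting itineraries.

Fix $\eps>0$. Using Lemmas \ref{lemma:injective} and
\ref{lemma:vectors}, partition $W$ into definable sets
$Z_1,\ldots,Z_\ell$ so that each $Z_\alpha$ has diameter at most
$\eps$, is contained in one of the sets $R_b$, and satisfies one of
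the following two conditions:
\begin{itemize}
\item[(a)] $\varphi(Z_\alpha)\cap W=\emptyset$;
\item[(b)] $\varphi(Z_\alpha)\subset R_{b(\alpha)}$ and
  $\tau\circ\varphi-\tau=v_{i(\alpha)}\circ F$ on $Z_\alpha$ for some
  indices $b(\alpha)$ and $i(\alpha)$.
\end{itemize}
The \emph{itinerary} of $x\in W_k$ is the sequence
$(\alpha_0,\ldots,\alpha_k)$ defined by
$\varphi^j(x)\in Z_{\alpha_j}$.

\begin{Proposition}
  \label{prop:itineraries}
  The points of $W_k$ have at most $C_\eps k^{rd}$ distinct
  itineraries, where $r$ is as in Lemma \ref{lemma:vectors}.
\end{Proposition}

\begin{proof}
  For $1\leq\alpha\leq\ell$ and $m\in\R^r$, set
  $$
  S_{\alpha,m}=\Big\{(c,t)\in\R^q\times\R^p\ \Big|\
  \Big(c,\ t+\sum_i m_iv_i(c)\Big)\in\Psi(Z_\alpha)\Big\}.
  $$
  This is a definable family of subsets of $\R^d$, independent of $k$.
  Consider its $J=\ell(k+1)^r$ members with $m\in\{0,\ldots,k\}^r$. We
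  claim that the itinerary of $x\in W_k$ is determined by $\alpha_0$
  and by the list of those members which contain $\Psi(x)$.

  Arguing by induction, assume that $\alpha_0,\ldots,\alpha_{j-1}$
  have been determined for some $1\leq j\leq k$. Since $x\in W_k$,
  these sets of the partition satisfy (b). Let $m_i$ be the number of
  times $i$ occurs among $i(\alpha_0),\ldots,i(\alpha_{j-1})$, and let
  $b=b(\alpha_{j-1})$. Then $\varphi^j(x)\in R_b$, and \eqref{eq:sum}
  holds for $\varphi^j(x)$ with this vector $m$. The map $\Psi$ is
  injective on $R_b$. Therefore, for every $Z_\alpha\subset R_b$,
  $$
  \varphi^j(x)\in Z_\alpha
  \quad\Longleftrightarrow\quad
  \Psi(\varphi^j(x))\in\Psi(Z_\alpha)
  \quad\Longleftrightarrow\quad
  \Psi(x)\in S_{\alpha,m}.
  $$
  This determines $\alpha_j$ and proves the claim. By (T5), the number
  of itineraries is at most $\ell\cdot CJ^d\leq C_\eps k^{rd}$.
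\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
  Let $E\subset K$ be as in the definition of $\sep_\eps(k)$. The
  inequalities in that definition are strict, so they persist when the
  points of $E$ are moved slightly. The set $W_k$ is dense in the
  neighborhood $V_k$ of $K$. Hence we can move the points of $E$ into
  $W_k$ keeping the inequalities. The resulting points have distinct
  itineraries, because the sets $Z_\alpha$ have diameter at most
  $\eps$. By Proposition \ref{prop:itineraries},
  $\sep_\eps(k)\leq C_\eps k^{D}$ with $D=rd$. The number $r$ is
  independent of $\eps$, and the theorem follows.
\end{proof}

\section{From piecewise translations to barcodes}
\label{sec:pf-B}

\subsection{Graphs of the iterates}
\label{sec:graphs}
Each iterate of $\varphi$ is analytic, but the iterates need not form
a definable family. The following result serves as a substitute. Set
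$$
\Gamma_k^\circ=\big\{\big(x,\varphi^k(x)\big)\mid x\in W_k\big\}.
$$

\begin{Proposition}
  \label{prop:graphs}
  There is a definable family $\{G_\xi\}$ of subsets of $W\times W$
  with $\dim G_\xi\leq d$ such that, for every $k\geq 1$, the set
  $\Gamma_k^\circ$ is covered by at most $Ck^r$ members of the family.
  Under the hypotheses of Lemma \ref{lemma:compact}, the exponent $r$
  can be replaced by $p$.
\end{Proposition}

\begin{proof}
  For $m\in\R^r$, set
  $$
  G_m=\Big\{(x,y)\in W\times W\ \Big|\ F(y)=F(x),\ \
  \tau(y)=\tau(x)+\sum_i m_iv_i(F(x))\Big\}.
  $$
  The projection $(x,y)\mapsto x$ has finite fibers on $G_m$ by Lemma
  \ref{lemma:injective}, and hence $\dim G_m\leq d$ by (T2). By
  \eqref{eq:sum}, the sets $G_m$ with $m\in\{0,\ldots,k\}^r$ cover
  $\Gamma^\circ_k$.

  In the setting of Lemma \ref{lemma:compact}, we use instead the sets
  $$
  G_{b,a,m}=\Big\{\big(x,\varphi^b(y)\big)\ \Big|\ o(y)=o(x),\ \
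  \tau(y)=\tau(x)+aw_0(x)+\sum_j m_jw_j(x)\Big\},
  $$
  where $b\in\{0,\ldots,s-1\}$, $a\in\R$ and $m\in\R^p$. They form a
  definable family and, as above, have dimension at most $d$. Write
  $k=as+b$ with integer $a$ and apply Lemma \ref{lemma:compact} to the
  points $x,\varphi^s(x),\ldots,\varphi^{(a-1)s}(x)$, which lie on one
  leaf. We see that $\Gamma_k^\circ$ is covered by the $(2Aa+1)^p$
  sets $G_{b,a,m}$ with $m\in\Z^p$ and $|m_j|\leq Aa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
\label{sec:pf-B2}
We take $K=V=M$, so that $d=2n$ and $W_k$ has full measure in $M$.

In the Liouville integrable case, let $W$ be the inverse image of the
set of regular values of $F\colon M\to\R^n$. The critical values form
a compact subanalytic set of measure zero, and $F$ is a submersion on
an open dense set. Hence $W$ is subanalytic, open and dense. It is
also invariant and all its leaves are compact. Thus Proposition
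\ref{prop:graphs} holds with exponent $p=n$. Let $\rho=n$ in this case
and $\rho=r$ in the general case.

\subsubsection{The volume bound}
The set $\Gamma_k\setminus\Gamma_k^\circ$ is the graph of a smooth map
over a set of measure zero, and so it has zero volume. By (T4), the
sets $G_\xi$ have uniformly bounded $d$-dimensional measure. Therefore,
$\vol(\Gamma_k)\leq Ck^\rho$.

\subsubsection{The barcode bound}
For $\sigma\in\R^N$, let $\psi_\sigma$ be the time-one map of the
Hamiltonian $x\mapsto\langle\sigma,x\rangle$ on $M\subset\R^N$. The
map $(\sigma,y)\mapsto\psi_\sigma(y)$ is analytic. The differentials
of the coordinate functions span every cotangent space of $M$. Hence
there is an open ball $B\subset\R^N$ centered at the origin such that
$\sigma\mapsto\psi_\sigma(y)$ is a submersion $B\to M$ for every
$y\in M$.

Fix $k$, and let $\Xi$ be the set of indices of at most $Ck^\rho$
members $G_\xi$ covering $\Gamma_k^\circ$. Consider the sets
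$$
G_{\xi,\sigma}=\{(x,y)\in G_\xi\mid\psi_\sigma(y)=x\}.
$$
They form a definable family independent of $k$. By (T1), there is a
constant $C'$ such that every finite set $G_{\xi,\sigma}$ has at most
$C'$ points. We claim that for almost all $\sigma\in B$,
\begin{itemize}
\item[(1)] the map $\psi_\sigma\varphi^k$ is non-degenerate;
\item[(2)] all its fixed points belong to $W_k$;
\item[(3)] the sets $G_{\xi,\sigma}$ are finite for all $\xi\in\Xi$.
\end{itemize}

Indeed, by the choice of $B$, the set
$$
\Sigma=\{(x,\sigma)\in M\times B\mid\psi_\sigma\varphi^k(x)=x\}
$$
is a manifold of dimension $N$, and its projection to $M$ is a
submersion. Condition (1) holds at the regular values of the
projection $\Sigma\to B$, and hence almost everywhere by Sard's
theorem. The part of $\Sigma$ lying over $M\setminus W_k$ has measure
zero, and therefore so does its image in $B$. This proves (2).
Finally, consider the definable set
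$$
\{(x,y,\sigma)\in G_\xi\times B\mid\psi_\sigma(y)=x\}.
$$
Its fibers over $G_\xi$ have dimension at most $N-d$, so it has
dimension at most $N$. By (T2), almost all of its fibers over $B$ are
finite, which proves (3).

For such a $\sigma$, every fixed point $x$ of $\psi_\sigma\varphi^k$
gives a point $(x,\varphi^k(x))$ of $G_{\xi,\sigma}$ for some
$\xi\in\Xi$. Thus
$$
\big|\Fix\big(\psi_\sigma\varphi^k\big)\big|\leq C'\cdot Ck^\rho.
$$
Letting $\sigma\to 0$ and using \eqref{eq:bars}, we obtain
$b_\eps(\varphi^k)\leq C'Ck^\rho$ for all $\eps>0$. This completes the
proof of the theorem. \qed

\section{From geodesics to topology}
\label{sec:pf-C}
Let $Q$ be as in Theorem \ref{thm:C}. We first show that geodesic arcs
grow polynomially, then transfer this bound to the homology of the
loop space, and finally apply rational homotopy theory.

\subsection{Counting geodesics}
\label{sec:counting}
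Denote by $n_T(x,y)$ the number of geodesic arcs from $x$ to $y$ of
length at most $T$.

\begin{Lemma}
  \label{lemma:geodesics}
  There is an integer $r\geq 1$ such that for almost every pair
  $(x,y)\in Q\times Q$ the points $x$ and $y$ are not conjugate and
  $n_T(x,y)\leq CT^r$ for some $C$ and all $T\geq 1$.
\end{Lemma}

\begin{proof}
  Let $\varphi$ be the time-one map of the Hamiltonian $|z|^2/2$ on
  $M=T^*Q$, and let $\pi\colon M\to Q$ be the projection. Apply
  Section \ref{sec:translations} with $K$ the unit sphere bundle and
  $V=\{1-\delta<|z|<1+\delta\}$ for a small $\delta>0$. The set $V$ is
  invariant, so $W_k$ has full measure in $V$.

  The geodesic arcs from $x$ to $y$ with length in the interval
  $I_k=\big((1-\delta)k,(1+\delta)k\big)$ correspond to the inverse
  images of $(x,y)$ under the map
  $$
  V\to Q\times Q,\qquad z\mapsto\big(\pi(z),\pi(\varphi^k(z))\big).
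  $$
  This is a smooth map between manifolds of the same dimension $d=2n$.
  Hence, for almost all $(x,y)$, these inverse images lie in $W_k$.
  Furthermore, by (T2), almost all fibers of
  $\pi\times\pi\colon G_\xi\to Q\times Q$ are finite. By (T1), the
  finite fibers have uniformly bounded cardinality. Only countably
  many $k$ and $\xi$ occur in the coverings from Proposition
  \ref{prop:graphs}. We conclude that for almost all $(x,y)$ and all
  $k$ there are at most $Ck^r$ arcs with length in $I_k$.

  By Sard's theorem, we may also assume that $x$ and $y$ are not
  conjugate, and then $n_T(x,y)$ is finite for every $T$. Pick
  integers $k_1<k_2<\ldots$ with
  $1+\delta/2\leq k_{i+1}/k_i\leq 1+\delta$. The intervals $I_{k_i}$
  with $k_i\leq T$ cover $[k_1,T]$, and summing the bounds over these
  intervals proves the lemma.
\end{proof}

Let $\F$ be a field and let $\mathcal H=\Hh_*(\Omega Q;\F)$ be the
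homology of the whole based loop space, equipped with the Pontryagin
product. For a subspace $E\subset\mathcal H$, denote by $E^t$ the span
of all products of at most $t$ elements of $E$.

\begin{Lemma}
  \label{lemma:growth}
  For every finite-dimensional $E\subset\mathcal H$, there is a
  constant $C_E$ such that $\dim E^t\leq C_Et^r$ for all $t\geq 1$.
\end{Lemma}

\begin{proof}
  Take $(x,y)$ as in Lemma \ref{lemma:geodesics} and use $x$ as the
  base point. Let $\mathcal H(T)\subset\mathcal H$ be the image of the
  homology of the set of loops with
  $\int_0^1|\dot\gamma|^2\,dt\leq T^2$. Every class lies in some
  $\mathcal H(T)$. Concatenating two loops with the time divided in
  the ratio $T:T'$, we see that
  $\mathcal H(T)\cdot\mathcal H(T')\subset\mathcal H(T+T')$.

  Likewise, attaching a shortest arc from $x$ to $y$ is a homotopy
  equivalence from $\Omega Q$ to the space of paths from $x$ to $y$.
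  On the loops of energy at most $T^2$, it is homotopic to a map into
  the paths of energy at most $(T+\operatorname{diam}Q)^2$. By Morse
  theory, \cite[Sects.\ 16 and 17]{Mi}, for $T\geq 1$ we have
  \begin{equation}
    \label{eq:Morse}
    \dim\mathcal H(T)\leq n_{T+\operatorname{diam}Q+1}(x,y)\leq CT^r.
  \end{equation}
  If $E\subset\mathcal H(T)$, then $E^t\subset\mathcal H(tT)$, and the
  lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
\label{sec:pf-C2}
Assertion (iii) is now immediate. By a theorem of Gromov, for a closed
simply connected $Q$ there is a constant $C$ such that
$\Hh_i(\Omega Q;\F)\subset\mathcal H(Ci)$ for all $i\geq 1$; see
\cite{Gr78} and \cite[Chap.\ 5]{Pa99}. It remains to apply
\eqref{eq:Morse}.

In the rest of the proof, $\F=\Q$ and $G=\pi_1(Q)$.

\subsubsection{The fundamental group}
We have $\Hh_0(\Omega Q;\Q)=\Q[G]$, so $G$ has polynomial growth by
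Lemma \ref{lemma:growth}. Hence $G$ is virtually nilpotent by
\cite{Gr81}, and the ring $\Q[G]$ is Noetherian by \cite{Ha}.

\subsubsection{Finite type}
Let $L=\pi_*(\Omega\tQ)\otimes\Q$ be the homotopy Lie algebra of
$\tQ$, so that $L_j=\pi_{j+1}(Q)\otimes\Q$ for $j\geq 1$. By the
Milnor--Moore theorem, \cite{MM}, the subalgebra
$\Hh_*(\Omega\tQ;\Q)\subset\mathcal H$ is the universal enveloping
algebra of $L$. The standard action of $G$ on $L$ is given by
conjugation in $\mathcal H$.

We claim that the $G$-orbit of every $\zeta\in L_j$ spans a
finite-dimensional space. Let $S\ni 1$ be a finite symmetric
generating set of $G$, and let $L(t)$ be the span of the elements
$g\zeta g^{-1}$ with $g\in S^t$. If $L(t+1)=L(t)$ for some $t$, then
this space is $G$-invariant and the claim holds. Otherwise,
$\dim L(t)\geq t$ for all $t$. Let $E$ be the span of $S$ and $\zeta$,
so that $L(t)\subset E^{2t+1}$. By the Poincar\'e--Birkhoff--Witt
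theorem, the ordered products of $r+1$ distinct elements of a basis of
$L(t)$ are linearly independent. Therefore,
$$
\binom{t}{r+1}\leq\dim E^{(r+1)(2t+1)}\leq Ct^r,
$$
which is impossible for large $t$. This proves the claim.

Next, we show that every $L_j$ is finite-dimensional. Assume that this
is known in degrees below $j$. Let $P$ be the Postnikov stage of $\tQ$
which retains the homotopy groups of degree at most $j$. Then $P$ has
finite-dimensional rational homology in each degree. By the exact
sequence
$$
\Hh_{j+2}(P;\Q)\to L_j\to\Hh_{j+1}(\tQ;\Q),
$$
the Hurewicz map on the right has finite-dimensional kernel. Since $Q$
is closed and $\Q[G]$ is Noetherian, $\Hh_{j+1}(\tQ;\Q)$ and all its
submodules are finitely generated over $\Q[G]$. The Hurewicz map is
equivariant, and thus its image is spanned by the images of finitely
many $G$-orbits in $L_j$. By the claim, this image is
finite-dimensional. Hence so is $L_j$.

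It follows that $\tQ$ has finite-dimensional rational homology in each
degree. As $\tQ$ is an $n$-manifold, $\dim\Hh_*(\tQ;\Q)<\infty$.

\subsubsection{Ellipticity}
Let $E\subset L$ be spanned by $e$ linearly independent elements of
even degree. Again by the Poincar\'e--Birkhoff--Witt theorem,
$\dim E^t\geq\binom{t+e}{e}$, and hence $e\leq r$ by Lemma
\ref{lemma:growth}. Thus the odd rational homotopy groups of $\tQ$
vanish above some degree $j\geq 1$.

Let $Y$ be the $j$-connected covering of $\tQ$. Its rational homotopy
is concentrated in even degrees. Therefore, its minimal model has zero
differential, and $\Hh^*(Y;\Q)$ is the polynomial algebra on the dual
of $\pi_*(Y)\otimes\Q$. On the other hand, the map $Y\to\tQ$ is
injective on homotopy groups. By the mapping theorem, \cite[Thm.\
28.6]{FHT}, the rational Lusternik--Schnirelmann category of $Y$ does
not exceed that of $\tQ$, which is at most $n$. Hence $\Hh^*(Y;\Q)$
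has finite cup-length, and $\pi_*(Y)\otimes\Q=0$. We conclude that $L$
is finite-dimensional, which completes the proof of (i).

\subsubsection{Betti numbers}
Let $m$ be the largest degree with $\Hh^m(\tQ;\Q)\neq 0$. By a theorem
of Pavlov, \cite{Pav}, rational ellipticity implies that
\begin{equation}
  \label{eq:Pavlov}
  \dim\Hh^b(\tQ;\Q)\leq\binom{m}{b}\quad\textrm{for all } b.
\end{equation}

Let $Q'\to Q$ be a finite covering whose fundamental group $G'$ is
nilpotent and torsion-free. Then $G'$ is the fundamental group of a
closed orientable nilmanifold of some dimension $h$, and it is
obtained by $h$ successive infinite cyclic extensions. Let $U$ be a
finite-dimensional rational representation of $G'$. By induction on
$h$, using the Hochschild--Serre spectral sequence, we have
\begin{equation}
  \label{eq:nil}
  \dim\Hh^a(G';U)\leq\binom{h}{a}\dim U.
\end{equation}
Moreover, by Poincar\'e duality, $\Hh^h(G';U)$ is the space of
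coinvariants of $U$.

Consider the spectral sequence
$$
E_2^{a,b}=\Hh^a\big(G';\Hh^b(\tQ;\Q)\otimes U\big)
\ \Longrightarrow\ \Hh^{a+b}(Q';U).
$$
When $U$ is the dual of $\Hh^m(\tQ;\Q)$, the corner term $E_2^{h,m}$
maps onto $\Q$ by the trace, and it survives to the limit. Hence
$h+m\leq n$. Now take $U=\Q$. The rational cohomology of $Q$ injects
into that of $Q'$, so \eqref{eq:Pavlov} and \eqref{eq:nil} give
$$
\dim\Hh^i(Q;\Q)\leq\sum_{a+b=i}\binom{h}{a}\binom{m}{b}
=\binom{h+m}{i}\leq\binom{n}{i}.
$$
This proves (ii) and completes the proof of the theorem. \qed

\end{document}
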